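\documentclass{amsart}

\usepackage{amssymb}

\def\Z{{\mathbb Z}}
\def\Q{{\mathbb Q}}
\def\C{{\mathbb C}}
\def\F{{\mathbb F}}
\def\L{{\mathbb L}}
\def\D{{\mathbb D}}

\def\cA{{\mathcal A}}
\def\cF{{\mathcal F}}
\def\M{{\mathcal M}}
\def\N{{\mathcal N}}
\def\T{{\mathcal T}}
\def\U{{\mathcal U}}

\def\g{{\mathfrak g}}
\def\q{{\mathfrak q}}
\def\bP{{\mathbf P}}

\newcommand\im{\operatorname{im}}
\newcommand\Hom{\operatorname{Hom}}
\newcommand\Aut{\operatorname{Aut}}
\newcommand\Tor{\operatorname{Tor}}
\newcommand\Alt{\operatorname{Alt}}
\newcommand\Gr{\operatorname{Gr}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{remark}
\newtheorem{question}[theorem]{Question}

\begin{document}

\title[Torelli Groups at Odd Primes]{Infinitesimal Presentations of the
Torelli Groups at Odd Primes}
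\author{Claude}
\date{Autonomous unpublished manuscript}


\maketitle

\tableofcontents

\section{Introduction}

The lower central series $\gamma_\bullet G$ of a finitely generated group
$G$ gives rise to a graded Lie algebra $\Gr G$ over $\Z$. For each prime
$\ell$ it also gives a tower
$$
\cdots \to G/\gamma_4 \otimes \Z_\ell \to G/\gamma_3\otimes \Z_\ell
\to G/\gamma_2 \otimes \Z_\ell = H_1(G,\Z_\ell)
$$
of nilpotent pro-$\ell$ groups, whose limit is the pro-$\ell$ completion of
$G$. Lazard \cite{lazard} showed that the stages of class less than $\ell$
are exponentials of Lie algebras over $\Z_\ell$. The Malcev Lie algebra is
what remains of this tower when $\ell$ is inverted. It sees neither the
torsion in $\Gr G$, nor those relations which follow from the others only
after division by $\ell$.

Hain \cite{hain} proved that the Malcev Lie algebra of the Torelli group has
an explicit quadratic presentation when the genus is at least 6. In this
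paper we show that, in large genus, no further generators or relations are
needed at any odd prime.

Let $S$ be a closed oriented surface of genus $g\ge 3$. We write
$\Gamma_{g,r}^n$ for its mapping class group with $n$ marked points and $r$
boundary components, and $T_{g,r}^n$ for the kernel of the action of this
group on $H_1(S,\Z)$. The letter $T$ will stand for any one of $T_g$, $T_g^1$
and $T_{g,1}$. Set
$$
A = \Z[1/2],\qquad H = H_1(S,A),\qquad V = H_1(T,A).
$$
By Johnson's theorem \cite{johnson}, $V$ is the free $A$-module
$\Lambda^3H/H$ when $T=T_g$, and is $\Lambda^3 H$ in the other two cases.

Let $R$ be the set of elements of $\Lambda^2 V$ that are quadratic relations
of $\Gr T\otimes \Q$. For $T_g$, this is the intersection of $\Lambda^2 V$
with the $Sp_g$ invariant complement of $V(2\lambda_2)+V(0)$ in
$\Lambda^2V\otimes\Q$, where $V(\lambda)$ is the irreducible representation
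of highest weight $\lambda$. For the other two groups, see
\cite[\S11]{hain} and \cite{habegger-sorger}. Let $\L(V)$ be the free Lie
algebra over $A$ on $V$, and set
$$
\q = \L(V)/(R).
$$
Hain's theorem says that, when $g\ge 6$, the Malcev Lie algebra of $T$ is the
completion of $\q\otimes\Q$. Finally, set $m_w=1$ when $w\le 3$, and otherwise
$$
m_w = \prod_{\ell \text{ odd prime}} \ell^{\,e(\ell,w)},\qquad
e(\ell,w) = \sum_{i\ge 0}\left\lfloor\frac{w-3}{(\ell-1)\ell^i}\right\rfloor.
$$
Thus $m_4=1$, $m_5=m_6=3$ and $m_7=m_8=45$.

\begin{theorem}\label{main}
Suppose that $g\ge 86$ and that $\ell$ is an odd prime. Let $\T$ be the
pro-$\ell$ completion of $T$.
\begin{enumerate}
\item[(i)] The group $\T$ has a minimal presentation whose generators
correspond to a basis of $V$, and whose relators lie in $\gamma_2$ of the free
pro-$\ell$ group and reduce mod $\gamma_3$ to a basis of $R$.
\item[(ii)] For all $c<\ell$, the Lazard Lie algebra of $\T/\gamma_{c+1}\T$ is
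isomorphic to $(\q/\q_{>c})\otimes\Z_\ell$.
\item[(iii)] The identity of $V$ extends to a surjection
$\q \to \Gr T\otimes A$ of graded Lie algebras. For all $w$, its kernel in
degree $w$ is annihilated by $m_w$.
\end{enumerate}
When $6\le g<86$, the same statements hold away from a finite set of primes
that depends only on $g$.
\end{theorem}

The prime 2 has to be excluded, as $H_1(T,\Z)$ has 2-torsion \cite{johnson}.
The range in (ii) is the whole range of Lazard's correspondence. Note that
$m_w$ does not depend on the genus.

\begin{corollary}
If $g\ge 86$, then $\q_w \to \Gr^w T\otimes A$ becomes an isomorphism when the
primes $\le w-2$ are inverted. In particular, Hain's presentation computes
$\Gr^3 T$ and $\Gr^4 T$ over $\Z[1/2]$. \qed
\end{corollary}

Over $\Q$, Hain's theorem has been strengthened several times. It holds for
all $g\ge 4$ \cite{hain:three}. The Lie algebra $\q\otimes\Q$ is Koszul in a
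stable range \cite{krw:lie,fnw}, and the Johnson homomorphism is stably
injective on it in degrees $\neq 2$ \cite{naef-willwacher}. Minahan and Putman
\cite{minahan-putman} showed that $R\otimes \Q$ is all of $H_2(T,\Q)$ when
$g\ge 6$. Less is known over $\Z$. Faes, Massuyeau and Sato \cite{fms}
determined $\Gr^2 T$, and Gaifullin \cite{gaifullin} proved that $H_k(T_g,\Z)$
is finitely generated when $k\le g-2$. These last three results are the
closest to ours, and we use all of them. They leave open which primes occur in
the torsion of $H_2(T,\Z)$. Most of our effort goes into showing that no odd
prime does.

\begin{theorem}\label{h2}
If $g\ge 86$, then $H_2(T,\Z[1/2]) \to \Lambda^2 V$ is injective with image
$R$. Consequently, $H^2(T,\F_\ell)$ is spanned by cup products of classes of
degree one for every odd prime $\ell$.
\end{theorem}

The kernel $K$ of this map is a finite $Sp_g(\Z)$ module. We show that each of
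its simple quotients has non-zero coinvariants under the subgroup of
$Sp_g(\Z)$ that fixes the homology of ten handles. The coinvariants of $K$, on
the other hand, inject into the second homology of one of Putman's partial
Torelli groups \cite{putman:partial}. That group can be computed by homotopy
theory \cite{grw}, and has no odd torsion. The idea of recovering the homology
of the Torelli group from stable homology of moduli spaces is due, over $\Q$,
to Kupers and Randal-Williams \cite{krw:coho}.

To pass from (\ref{h2}) to (\ref{main}), we use a Galois automorphism of $\T$
where Hain uses Hodge theory. That Galois weights give formality at $\ell$ in a
range of about $\ell$ degrees is a known principle; see, for example,
\cite{cirici-horel,bbh}.

Theorem \ref{main} falls short of the statement one would most like to have,
namely that $\q\cong \Gr T\otimes A$ in all degrees and for all $g\ge 6$. We
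can neither prove nor disprove this.

\section{Review of the Homology of Torelli Groups}
\label{review}

Homology has coefficients in $A$ unless others are indicated. Fix a symplectic
basis $a_1,b_1,\dots,a_g,b_g$ of $H_1(S,\Z)$. Set
$\omega = \sum a_i\wedge b_i$ and $\pi=\pi_1(S)$. The three Torelli groups are
related by extensions
\begin{equation}\label{birman}
1 \to \Z \to T_{g,1} \to T_g^1 \to 1 \quad\text{and}\quad
1 \to \pi \to T_g^1 \to T_g \to 1.
\end{equation}
The first is central. In the second, $H_1(\pi)\to H_1(T_g^1)$ is, up to sign,
the injection $x\mapsto x\wedge\omega$.

The five term exact sequence of $T \to T/\gamma_2T$ gives an exact sequence
\begin{equation}\label{five}
0 \to K \to H_2(T) \to \Lambda^2 V \stackrel{\beta}{\to}
\Gr^2 T\otimes A \to 0
\end{equation}
of $Sp_g(\Z)$ modules, in which $\beta$ is the bracket. This defines $K$.

\begin{theorem}[Morita, Hain, Faes--Massuyeau--Sato]\label{gr2}
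Suppose that $g\ge 3$ and set $Q=\Gr^2T_{g,1}\otimes A$. The second Johnson
homomorphism gives an equivariant exact sequence of free $A$-modules
$$
0 \to Z \to Q \to D \to 0, \qquad D = S^2\Lambda^2H/\Lambda^4H,
$$
where $Z$ is a trivial module of rank one. It is natural with respect to
$T_{g,1}\to T_{g+1,1}$, and this inclusion is injective on $Q$. \qed
\end{theorem}

Morita \cite{morita:one,morita:two} proved the surjectivity, and constructed an
invariant, the core of the Casson invariant, which is compatible with
stabilization and detects $Z$. The rank of $Z$ was found in \cite{hain}. The
absence of torsion is the main result of \cite{fms}.

\begin{proposition}\label{saturated}
For each of the three groups $T$, the module $\Gr^2 T\otimes A$ is torsion
free, so that $\ker\beta=R$. Moreover,
$\Gr^2\pi\otimes A = \Lambda^2H/A\omega$ injects into $\Gr^2T_g^1\otimes A$.
\end{proposition}

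\begin{proof}
The module $\Gr^2T_g^1\otimes A$ is the quotient of $Q$ by the class of the
boundary twist. The image of this class in $D$ is a unit multiple of
$\omega\cdot\omega$, which is non-zero mod every odd prime $\ell$. So the
quotient is torsion free.

Next, $\Gr^2T_g$ is the cokernel of $\Gr^2\pi\to\Gr^2T_g^1$. It suffices to
show that this map is injective mod every odd $\ell$. Since $\Gr T_g^1$ acts on
$\Gr \pi$ extending the adjoint action, we need only see that
$\Gr\pi\otimes\F_\ell=\L(H/\ell)/(\omega)$ has no center in degree 2. An
element of $\Lambda^2(H/\ell)$ that is not a multiple of $\omega$ has non-zero
image in the free Lie algebra on the quotient of $H/\ell$ by some lagrangian
subspace. That Lie algebra is a quotient of $\Gr\pi\otimes\F_\ell$ with trivial
center.
\end{proof}

\begin{theorem}[Gaifullin \cite{gaifullin}]
If $g\ge 4$, then $H_2(T_g,\Z)$ is finitely generated, and each transvection in
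$Sp_g(\Z)$ acts on it unipotently. \qed
\end{theorem}

\begin{theorem}[Minahan--Putman \cite{minahan-putman}; see also
\cite{putman:h2}]
If $g\ge 6$, then for each of the three groups $T$ the cup product
$\Lambda^2H^1(T,\Q)\to H^2(T,\Q)$ is surjective. Equivalently,
$K\otimes\Q=0$. \qed
\end{theorem}

\begin{corollary}\label{finite}
If $g\ge 6$, then $H_2(T)$ is a finitely generated $A$-module, and $K$ is a
finite group of odd order on which transvections act unipotently.
\end{corollary}

\begin{proof}
By the spectral sequences of (\ref{birman}), $H_2(T)$ has a finite filtration
whose graded pieces are subquotients of $H_2(T_g)$, $H_1(T_g)\otimes H$,
$\Lambda^3H$ and $A$. Now apply the two theorems.
\end{proof}

We shall need one more result. It is part of the theorem of Miller, Patzt and
Wilson \cite{mpw} that the groups $H_2(T_{g,1},\Z)$ have central stability
degree at most 9.

\begin{theorem}[Miller--Patzt--Wilson]\label{generation}
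If $g\ge 10$, then $H_2(T_{g,1},\Z)$ is generated as an $Sp_g(\Z)$ module by
the image of $H_2(T_{10,1},\Z)$. \qed
\end{theorem}

\section{Remarks on the Homology of $Sp_g(\Z)$}
\label{symplectic}

In Sections \ref{symplectic}--\ref{bordered} we assume that $g\ge 86$ and that
$T=T_{g,1}$. Set $E=\Lambda^2V=\Lambda^2\Lambda^3H$.

For a subset $X$ of $\{1,\dots,g\}$, let $H_X$ be the span of the $a_i$ and
$b_i$ with $i\in X$. Let $G_X\cong Sp_{g-|X|}(\Z)$ be the subgroup of
$Sp_g(\Z)$ that fixes $H_X$ pointwise. When a module $M$ is obtained by
applying a functor to $H$, as $V$, $E$ and $D$ are, we write $M_X$ for the value
of the functor on $H_X$. Set $Q_X=\beta(E_X)$ and $R_X=R\cap E_X$.

Let $T_X$ be the Torelli group of a subsurface with one boundary component and
homology $H_X$. Each element of $G_X$ is induced by a diffeomorphism supported
outside this subsurface, so $G_X$ fixes the image of $H_2(T_X)$ in $H_2(T)$. By
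(\ref{gr2}), when $|X|\ge 3$ the module $R_X$ is the image of $H_2(T_X)$ in $E$,
and $Q_X\to D_X$ is surjective.

Set
$$
I=\{1,\dots,10\},\qquad J=\{1,\dots,13\},\qquad H=H_I\oplus W,
$$
where $W$ is the orthogonal complement of $H_I$. For each of the modules $M$
above, $G_J$ fixes $M_J$, so there is a map
$$
H_2(G_J)\otimes M_J \to H_2(G_I,M).
$$
We call the elements of its image {\it product classes}. All the homology
groups of $G_I$ and $G_J$ that occur below lie well inside the stable range
\cite{charney,rw-wahl}. Recall that $H_p(G_I)=A,0,A$ for $p=0,1,2$.

Each perfect matching $\mu$ of $\{1,\dots,n\}$ determines a contraction
$c_\mu:W^{\otimes n}\to A$.

\begin{proposition}\label{tensors}
If $n\le 6$ and $p\le 2$, then the contractions induce an isomorphism
$$
H_p(G_I,W^{\otimes n}) \to \bigoplus_\mu H_p(G_I).
$$
In particular, $H_1(G_I,W^{\otimes n})=0$. The group $H_2(G_I,W^{\otimes n})$
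is the image of $H_2(G_J)\otimes(W\cap H_J)^{\otimes n}$.
\end{proposition}

\begin{proof}
Let $\bP$ be the category of finitely generated free abelian groups, and
$\Alt(P)$ the set of alternating forms on $P$. Djament \cite{djament} proved
that, for each polynomial functor $\Phi$ on $\bP$,
$$
H_\bullet(Sp_\infty(\Z),\Phi(\Z^\infty)) \cong
\Tor_\bullet^{\bP\times Sp_\infty(\Z)}(\Z[\Alt],\Phi),
$$
where $Sp_\infty(\Z)$ acts trivially on the right hand side. Take
$\Phi(P)=P^{\otimes n}\otimes A$. By the sum--diagonal adjunction,
$\Tor^\bP(\Z[\Alt],\Phi)$ is the Tor over $\bP^n$ of
$P_1\otimes\dots\otimes P_n\otimes A$ with
$$
\Z[\Alt(P_1\oplus\dots\oplus P_n)] =
\bigotimes_i\Z[\Alt(P_i)]\otimes\bigotimes_{i<j}\Z[\Hom(P_i,P_j^\ast)].
$$
Split each factor into $\Z$ and its augmentation ideal. The resulting summands
are indexed by graphs on $\{1,\dots,n\}$, with loops allowed.

A graph contributes nothing if it has an isolated vertex. By Pirashvili's
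vanishing lemma \cite{pirashvili}, it contributes nothing if two of its edges
(or an edge and a loop) share a vertex. Nor does it contribute if some vertex
$i$ carries only a loop, since $-1\in\Aut P_i$ then acts on one argument of Tor
by $1$ and on the other by $-1$. Only the perfect matchings remain. Since
$\Z[\Hom(P_i,P_j^\ast)]$ is representable in $P_i$, each edge of a matching
contributes the factor $\Tor^\bP(P^\ast,P)\otimes A$. This is the Mac Lane
homology of $\Z$ tensored with $A$, which is $A,0,0$ in degrees $0,1,2$
\cite{franjou-pirashvili}. By the K\"unneth theorem, the two sides of the map
in the statement are therefore free $A$-modules of the same rank.

Let $e_\mu$ be the monomial with $a_{10+k}$ and $b_{10+k}$ in the two places of
the $k$th pair of $\mu$. It lies in $(W\cap H_J)^{\otimes n}$, and
$c_\mu(e_\nu)=\pm\delta_{\mu\nu}$. So the images of the
$H_p(G_J)\otimes e_\mu$ map onto the right hand side. Both assertions follow.
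\end{proof}

\begin{corollary}\label{exterior}
The group $H_1(G_I,M)$ vanishes when $M$ is $\Lambda^4H$ or $E$. The group
$H_2(G_I,M)$ consists of product classes when $M$ is $V$ or $D$.
\end{corollary}

\begin{proof}
Since $-1\in G_I$ is central, a tensor module of odd degree in $W$ has no
homology. Both $\Lambda^4H$ and $E$ are direct summands of sums of modules
$\Lambda^aW\otimes\Lambda^bW$ with $a,b\le 3$. When $a,b\le 2$, these are
summands of tensor powers of $W$. So for the first assertion we need only
consider $\Lambda^3W\otimes W$ and $\Lambda^3W\otimes\Lambda^3W$.

These are the coinvariants of $W^{\otimes n}\otimes\epsilon$ under the groups
$\Sigma=\Sigma_3$ and $\Sigma=\Sigma_3\times\Sigma_3$, where $n=4$ and $6$
respectively, and $\epsilon$ is the sign character. Their first homology is
therefore a quotient of
$$
H_1(G_I\times\Sigma,W^{\otimes n}\otimes\epsilon) \cong
H_1(\Sigma,H_0(G_I,W^{\otimes n})\otimes\epsilon).
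$$
By (\ref{tensors}), this is a sum, over the $\Sigma$ orbits of matchings, of
the first homology of the stabilizer with coefficients in a character. With one
exception, the stabilizers are 2-groups. The exception is the matching that
joins $i$ to $i+3$. Its stabilizer is the diagonal $\Sigma_3$, the character
is trivial, and $H_1(\Sigma_3,A)=0$.

The part of $V=\Lambda^3(H_I\oplus W)$ of even degree in $W$ is a sum of copies
of $A$ and $\Lambda^2W$, and $S^2\Lambda^2H$ is a natural summand of
$H^{\otimes 4}$. By (\ref{tensors}), the second homology of both consists of
product classes. Since $H_1(G_I,\Lambda^4H)=0$, the group
$H_2(G_I,S^2\Lambda^2H)$ surjects onto $H_2(G_I,D)$.
\end{proof}

To treat $Q$ and $R$ we need to know where $Z$ is supported. Write
$D=\bigoplus D^Y$, where $D^Y$ is spanned by the monomials in the $a_i$ and
$b_i$ whose set of indices is exactly $Y$. Then
$D_X=\bigoplus_{Y\subseteq X}D^Y$.

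\begin{lemma}\label{support}
If $|X|\ge 3$, then $Z\subseteq Q_X$.
\end{lemma}

\begin{proof}
Since $Z$ is a trivial module, $Z'=Z\cap Q_X$ is the same for all three element
sets $X$. The modules $E$, $R$, $Q$ and $D$ are graded by the characters of the
diagonal torus of $Sp_g$, and $Z$ has weight 0. A monomial of weight 0 involves
at most three indices if it lies in $E$, and at most two if it lies in $D$.

Choose a basis of the weight 0 part of each $D^Y$. Lift each basis element
$d\in D^Y$ to some $\tilde d\in Q_X$, where $X\supseteq Y$ and $|X|=3$. The map
$\gamma\mapsto\gamma\tilde d-\tilde d$ is a homomorphism $G_Y\to Z$, and is
zero as $G_Y$ is perfect. So $\tilde d$ lies in $Q_X$ for {\it every} three
element set $X\supseteq Y$. It follows that the weight 0 part of each $Q_X$
with $|X|=3$ lies in the span of $Z'$ and the $\tilde d$. The same is then true
of the weight 0 part of $Q$. Since the $d$ are linearly independent, $Z=Z'$.
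\end{proof}

\begin{proposition}\label{h1R}
We have $H_1(G_I,R)=0$.
\end{proposition}

\begin{proof}
Since $Z\subseteq Q_J$ and $Q_J$ surjects onto $D_J$, it follows from
(\ref{gr2}) and (\ref{exterior}) that $H_2(G_I,Q)$ consists of product classes.
These lift to $H_2(G_I,E)$. So in the exact sequence
$$
H_2(G_I,E)\to H_2(G_I,Q)\to H_1(G_I,R)\to H_1(G_I,E)
$$
the first map is surjective. The last group vanishes by (\ref{exterior}).
\end{proof}

\begin{proposition}\label{lifting}
The map $H_k(\Gamma_{g-13,1})\to H_k(G_J)\cong H_k(G_I)$ is surjective when
$k=2,3$.
\end{proposition}

\begin{proof}
When $k=2$, the cokernel injects into $H_0(G_J,H_1(T_{g-13,1}))$, which
vanishes as $-1\in G_J$ acts on the coefficients by $-1$.

Suppose that $k=3$. By the Hurewicz theorem, $H_3(Sp_\infty(\Z),\Z)$ is a
quotient of $\pi_3(BSp_\infty(\Z)^+)\cong\Z/24$; see \cite{hermitian}. So
$H_3(G_I)$ has order at most 3. By Harer stability \cite{harer}, it suffices to
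show that $H_3(\Gamma_h)\to H_3(Sp_h(\Z))$ is non-zero for arbitrarily large
$h$. Let $\Z/3$ act freely on a closed surface of genus $h=3m+1$, where $m$ is
prime to 3. Its first complex homology is $\C^2\oplus\C[\Z/3]^{2m}$. The second
Chern class of this representation is $-2m\,x^2\neq 0$, where $x$ generates
$H^2(\Z/3,\Z)$.\end{proof}

\section{Partial Torelli Groups}
\label{partial}

Let $\Gamma_I$ be the inverse image of $G_I$ in $\Gamma_{g,1}$, so that there
is an extension
\begin{equation}\label{partial_ext}
1 \to T \to \Gamma_I \to G_I \to 1.
\end{equation}
It is the stabilizer of the orthogonal projection $H_1(S,\Z)\to\Z^{20}$ onto
the homology of the first ten handles.

In general, the stabilizer in $\Gamma_{g,1}$ of a surjection
$H_1(S,\Z)\to\Z^m$ is called a {\it partial Torelli group}. One stabilizes it
by adding handles on whose homology the surjection vanishes. Its classifying
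space is a component of the moduli space of surfaces with a map to the torus
$(S^1)^m$.

\begin{theorem}\label{stable}
\begin{enumerate}
\item (Putman \cite[Theorem A]{putman:partial}) Stabilization is an
isomorphism on the $k$th integral homology of these groups when
$g\ge(m+2)k+2m+2$.
\item (Galatius--Randal-Williams \cite[Theorem 1.5]{grw}) The direct limit of
their homology under stabilization is the homology of
$$
\Omega_0^\infty\big(MTSO(2)\wedge (S^1)^m_+\big). \qed
$$
\end{enumerate}
\end{theorem}

When $m=20$ and $k=2$, Putman's bound is $g\ge 86$. This is the origin of the
number in Theorem \ref{main}.

\begin{corollary}\label{torsion_free}
The group $H_2(\Gamma_I)$ is torsion free.
\end{corollary}

\begin{proof}
The spectrum $MTSO(2)=\C P^\infty_{-1}$ has one cell in each even dimension
$\ge -2$. The only odd torsion in the first four stable stems is the $\Z/3$ in
the third. The copy of it on the bottom cell is killed by the 2-cell, as the
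mod 3 Steenrod operation $P^1$ is non-zero on the Thom class. Therefore
$$
\pi_k(MTSO(2))\otimes A = A,\,0,\,A,\,0,\,A \quad\text{for } k=-2,\dots,2.
$$
Since a torus is stably a wedge of spheres, $\pi_1\otimes A$ and
$\pi_2\otimes A$ of the infinite loop space in (\ref{stable}) are free
$A$-modules. The first $k$-invariant of a spectrum is annihilated by 2. So
$H_2(\Gamma_I)$ is isomorphic to $(\pi_2\oplus\Lambda^2\pi_1)\otimes A$.
\end{proof}

\begin{proposition}\label{coinvariants}
We have $H_0(G_I,K)=0$.
\end{proposition}

\begin{proof}
Consider the homology spectral sequence of (\ref{partial_ext}). The
differentials into $E_{0,2}$ come from $E_{2,1}$ and $E_{3,0}$, and
$$
E^2_{2,1}=H_2(G_I,V),\qquad E^2_{3,0}=H_3(G_I).
$$
The extension (\ref{partial_ext}) receives a map from the product extension
$$
1\to T_J\to T_J\times\Gamma_{g-13,1}\to\Gamma_{g-13,1}\to 1,
$$
all of whose differentials vanish. By (\ref{exterior}) and (\ref{lifting}),
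this map is surjective on $E^2_{2,1}$ and $E^2_{3,0}$. It follows that
$$
H_0(G_I,H_2(T))\to H_2(\Gamma_I)
$$
is injective.

By (\ref{five}) and (\ref{saturated}), $H_2(T)$ is an extension of $R$ by $K$.
So (\ref{h1R}) implies that $H_0(G_I,K)$ injects into $H_0(G_I,H_2(T))$. It is
thus a finite subgroup of a torsion free group.
\end{proof}

\section{The Second Homology of $T_{g,1}$}
\label{bordered}

It remains to show that the $G_I$ coinvariants detect $K$. We would like to
apply (\ref{generation}), but that result concerns $H_2(T)$ and not its
submodule $K$. The next two results bridge the gap. Set $B=\{1,2,3\}$.

\begin{lemma}\label{retraction}
There is an $A$-linear retraction $p:E\to R$ such that $p(E_X)\subseteq R_X$
for all $X\supseteq B$.
\end{lemma}

\begin{proof}
Choose a basis of each $D^Y$ and lift it to $Q_{B\cup Y}$. These lifts,
together with a generator of $Z$, form a basis of $Q$. Define a section $\sigma$
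of $\beta:E\to Q$ by lifting them further to $E_{B\cup Y}$, and by lifting the
generator of $Z$ to $E_B$. The latter is possible by (\ref{support}). If
$X\supseteq B$, then $Q_X$ is spanned by $Z$ and the basis elements with
$Y\subseteq X$, so that $\sigma(Q_X)\subseteq E_X$. Take $p=1-\sigma\beta$.
\end{proof}

\begin{proposition}\label{fixed}
Every simple quotient $L$ of the $Sp_g(\Z)$ module $K$ contains a non-zero
vector fixed by $G_I$.
\end{proposition}

\begin{proof}
Suppose not. Then $L^{G_X}=0$ whenever $|X|\le 10$. Push $H_2(T)$ out along
$K\to L$ to obtain an extension
$$
0\to L\to M\to R\to 0
$$
in which $M$ is a quotient of $H_2(T)$. We will show that it splits.

If $3\le|X|\le 10$, then each element of $R_X$ has a unique lift to $M$ that is
fixed by $G_X$. Indeed, a lift is provided by $H_2(T_X)$, and it is unique as
$L^{G_X}=0$.

The monomials form a basis of $E$, and the set $Y$ of indices of a monomial $e$
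has at most six elements. Define an $A$-linear map $s:E\to M$ by letting $s(e)$
be the lift of $p(e)\in R_{B\cup Y}$ that is fixed by $G_{B\cup Y}$. The
restriction of $s$ to $R$ is a section of $M\to R$. If $X\supseteq B$ and
$x\in R_X$, then $s(x)$ is fixed by $G_X$, as this is true of the image of each
monomial in $E_X$. When $|X|\le 10$, it is the only such lift of $x$.

We claim that $s|_R$ is equivariant. By (\ref{retraction}), $R=p(E)$ is spanned
by the $R_X$ with $X\supseteq B$ and $|X|=9$. The group $Sp_g(\Z)$ is generated
by elements $\gamma$ that act trivially on the orthogonal complement of
$H_{\{i,j\}}$ for some $i,j$. Take such an $X$ and $\gamma$, and let
$x\in R_X$. If $\{i,j\}$ does not meet $X$, then $\gamma\in G_X$ fixes both $x$
and $s(x)$. Otherwise $X'=X\cup\{i,j\}$ has at most ten elements, and $\gamma$
commutes with $G_{X'}$. So $\gamma s(x)$ is a lift of $\gamma x\in R_{X'}$ that
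is fixed by $G_{X'}$, and therefore equals $s(\gamma x)$.

It follows that $L$ is a quotient of $H_2(T)$. But by (\ref{generation}),
$H_2(T)$ is generated by vectors fixed by $G_I$. This is a contradiction.
\end{proof}

\begin{theorem}\label{h2_bordered}
If $g\ge 86$, then $H_2(T_{g,1})\to\Lambda^2V$ is injective.
\end{theorem}

\begin{proof}
Suppose that $K\neq 0$. By (\ref{finite}), it has a simple quotient $L$. This is
a finite dimensional vector space over $\F_\ell$ for some odd prime $\ell$, and
the $\ell^k$th power of each transvection acts trivially on it for some $k$. By
Mennicke's theorem \cite{mennicke,bms}, these powers generate the level
$\ell^k$ subgroup of $Sp_g(\Z)$. The kernel of
$Sp_g(\Z/\ell^k)\to Sp_g(\F_\ell)$ is a normal $\ell$-subgroup, and so acts
trivially on $L$. Thus $L$ is a simple $\F_\ell[Sp_g(\F_\ell)]$-module.

By Steinberg's restriction theorem, $L$ is the restriction of an irreducible
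rational representation of $Sp_g$. Since the Weyl group contains $-1$, it is
self dual. So $H_0(G_I,L)$ is dual to $L^{G_I}$, which is non-zero by
(\ref{fixed}). But $H_0(G_I,L)$ is a quotient of $H_0(G_I,K)$, which vanishes by
(\ref{coinvariants}).
\end{proof}

\section{The Second Homology of $T_g^1$ and $T_g$}

We now complete the proof of Theorem \ref{h2}. In view of (\ref{five}) and
(\ref{saturated}), we have to show that $K=0$ for the remaining two groups. The
assertion about cup products then follows, as $V$ is free and $R$ is a direct
summand of $\Lambda^2V$. In this section $V=\Lambda^3H$ and
$\overline V=V/H$.

The Gysin sequence of the first extension in (\ref{birman}) contains the exact
sequence
$$
H_2(T_{g,1})\to H_2(T_g^1)\to A.
$$
The first map is injective, since by (\ref{h2_bordered}) its composite with
$H_2(T_g^1)\to\Lambda^2V$ is. So $H_2(T_g^1)$ is torsion free, and its finite
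subgroup $K$ is zero.

Next consider $T_g$. Since $H_1(\pi)$ injects into $H_1(T_g^1)$, the map
$H_2(T_g^1)\to H_2(T_g)$ is surjective. Denote its kernel by $F$. The Johnson
homomorphism maps the second extension in (\ref{birman}) to the integral form of
$$
0\to H\to V\to\overline V\to 0,
$$
and induces an isomorphism of the terms $E^2_{1,1}=\overline V\otimes H$ of the
two spectral sequences. No differential leaves this term. Therefore $F$ surjects
onto
$$
(H\wedge V)/\Lambda^2H\cong\overline V\otimes H.
$$

Suppose that $z\in H_2(T_g)$ has trivial image in $\Lambda^2\overline V$. Any
lift $\tilde z\in H_2(T_g^1)$ has image in $H\wedge V$. After changing
$\tilde z$ by an element of $F$, we may assume that its image lies in
$\Lambda^2H$. This image is killed by the bracket, so by (\ref{saturated}) it is
a multiple of $\omega$. Since $\pm\omega$ is the image of the fundamental class
in $H_2(\pi)$, we can change $\tilde z$ by a further element of $F$ to make its
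image zero. Then $\tilde z=0$ by the previous case, and so $z=0$. \qed

\section{Galois Actions on Completed Torelli Groups}
\label{galois}

Fix an odd prime $\ell$ and let $\T$ be the pro-$\ell$ completion of $T$. The
following result is our substitute for the weight grading. It needs proof
because the Galois group acts naturally on a proper quotient of $\T$; cf.\
Hain and Matsumoto \cite{hain-matsumoto}.

\begin{proposition}\label{scaling}
If $g\ge 3$, then for each $q\in\Z_\ell^\times$ there is a continuous
automorphism of $\T$ that acts on $H_1(\T,\Z_\ell)=V\otimes\Z_\ell$ as
multiplication by $q$.
\end{proposition}

\begin{proof}
Let $\Gamma$ be the mapping class group corresponding to $T$, and $\M$ the
corresponding moduli stack over $\Q$. (A boundary component is replaced by a
non-zero tangent vector.) The profinite completion $\widehat\Gamma$ is a normal
subgroup of the \'etale fundamental group $\pi_1(\M)$. Let $N$ be the kernel of
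$\widehat\Gamma\to Sp_g(\widehat\Z)$, and $\U$ its maximal pro-$\ell$ quotient.
By the congruence subgroup property \cite{bms}, $T$ is dense in $N$. We thus
have an extension
\begin{equation}\label{central}
1\to C\to\T\to\U\to 1.
\end{equation}
Since $\Aut\T$ is profinite, the conjugation action of $\Gamma$ on $\T$ extends
to $\widehat\Gamma$. By density, $N$ acts by inner automorphisms, and hence
through $\U$. It follows that $C$ is central.

The Johnson homomorphism is defined by the action (outer, when $T=T_g$) on
$\pi/\gamma_3\pi\otimes\Z_\ell$. It therefore extends to a $\pi_1(\M)$
equivariant homomorphism from $N$ to
$\Hom(\Gr^1\pi,\Gr^2\pi)\otimes\Z_\ell$, taken mod inner derivations when
$T=T_g$. Since $V\otimes \Z_\ell$ injects into this module,
$$
H_1(\T,\Z_\ell)=H_1(\U,\Z_\ell)=V\otimes\Z_\ell.
$$
The homomorphism $\pi_1(\M)\to GSp_g(\Z_\ell)$ is surjective, as its image
contains $Sp_g(\Z_\ell)$ and its multiplier is the cyclotomic character. Choose
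$\sigma\in\pi_1(\M)$ whose image is the scalar $q$. Conjugation by $\sigma$ is
an automorphism of $\U$ that acts on $H_1$ by $q^2q^{-1}=q$. We have to lift it
to $\T$.

Since $H_1(\U,\Z_\ell)$ is free, the central extension (\ref{central}) is
determined by its transgression $H_2(\U,\Z_\ell)\to C$, which is surjective. So
it suffices to show that $\sigma$ preserves the kernel of the transgression. Set
$\D=\Q_\ell/\Z_\ell$. Dually, we have to show that $\sigma$ preserves the kernel
of $H^2(\U,\D)\to H^2(\T,\D)$. The second cohomology of the pro-$\ell$
completion of a finitely generated group injects into that of the group. So this
is also the kernel of $H^2(\U,\D)\to H^2(T,\D)$.

Denote level $m$ subgroups by $[m]$. Since $N$ is the intersection of the
closures of the $\Gamma[m]$, there are natural maps
$$
H^2(\U,\D)\stackrel{u}{\longrightarrow}\varinjlim_m H^2(\Gamma[m],\D)
\stackrel{v}{\longleftarrow}\varinjlim_m H^2(Sp_g(\Z)[m],\D).
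$$
The module $H^1(T,\D)$ is a union of finite submodules, so each 1-cocycle of
$Sp_g(\Z)[m]$ with values in it vanishes on a congruence subgroup. The
Hochschild--Serre spectral sequence then shows that $\im v$ is the kernel of
restriction to $H^2(T,\D)$. The subgroup in question is therefore
$u^{-1}(\im v)$.

By the comparison theorem, $v$ is the map on \'etale cohomology induced by the
period maps $\M[m]\to\cA_g[m]$ over $\overline\Q$, where $\cA_g$ is the moduli
stack of principally polarized abelian varieties. Since $\M\to\cA_g$ is defined
over $\Q$, the group $\pi_1(\M)$ acts compatibly on these two towers, and $u$
and $v$ are equivariant. So $\sigma$ preserves $u^{-1}(\im v)$.
\end{proof}

\section{Presentations}

We now prove Theorem \ref{main}. Suppose that $g\ge 6$ and that $\ell$ is an odd
prime that does not divide the order of $K$. By (\ref{finite}) this excludes
only finitely many primes, and by (\ref{h2}) it excludes no odd prime when
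$g\ge 86$. Write $V_\ell$, $R_\ell$ and $\q_\ell$ for the tensor products of
$V$, $R$ and $\q$ with $\Z_\ell$. All subgroups of pro-$\ell$ groups are
understood to be closed.

Let $\cF$ be the free pro-$\ell$ group on a basis of $V$. Lifting this basis to
$\T$ gives a surjection $\cF\to\T$ which is an isomorphism on $H_1$. Its kernel
$\N$ lies in $\gamma_2\cF$. We have $\Gr\cF=\L(V_\ell)$ and
$\Gr\T=\Gr T\otimes\Z_\ell$. Set
$$
\N_2=\N,\qquad \N_{k+1}=[\cF,\N_k].
$$

\begin{proposition}\label{relations}
The map $\N\to\Gr^2\cF=\Lambda^2V_\ell$ induces an isomorphism
$\N_2/\N_3\cong R_\ell$.
\end{proposition}

\begin{proof}
By Hopf's formula, $\N_2/\N_3=H_2(\T,\Z_\ell)$. Consider the maps
$$
H_2(T)\otimes\Z_\ell\to H_2(\T,\Z_\ell)\to\Lambda^2V_\ell.
$$
The first is surjective, being dual to the injection
$H^2(\T,\D)\to H^2(T,\D)$. By the choice of $\ell$, the composite is injective
with image $R_\ell$.
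\end{proof}

Elements of $\N$ generate it as a normal subgroup if and only if they generate
$\N_2/\N_3$. So lifts to $\N$ of a basis of $R$ form a minimal set of relators.
This proves (i).

For (iii), choose a topological generator $q$ of $\Z_\ell^\times$. Let $\phi$ be
the corresponding automorphism of $\T$ given by (\ref{scaling}), and lift it to
an endomorphism of $\cF$. The lift is an automorphism that preserves $\N$ and
acts on $\Gr^w\cF$ by $q^w$. By (\ref{relations}), it acts on $\N_2/\N_3$ by
$q^2$. The commutator induces surjections
$$
V_\ell\otimes(\N_k/\N_{k+1})\to\N_{k+1}/\N_{k+2},
$$
so it acts on $\N_k/\N_{k+1}$ by $q^k$ for all $k\ge 2$.

The map $\q\to\Gr T\otimes A$ exists, and is an isomorphism in degrees 1 and 2,
by (\ref{saturated}). Fix $w\ge 3$, and let $P_k$ be the image of
$\N_k\cap\gamma_w\cF$ in $\Gr^w\cF$. Then
$$
P_2\supseteq P_3\supseteq\dots\supseteq P_w.
$$
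Here $P_2$ is the kernel of $\Gr^w\cF\to\Gr^w\T$, and $P_w$ is the degree $w$
part of the ideal generated by $R_\ell$. So $P_2/P_w$ is the kernel of
$\q_\ell\to\Gr\T$ in degree $w$.

By (\ref{relations}), $\N\cap\gamma_3\cF=\N_3$, so that $P_2=P_3$. The group
$P_k/P_{k+1}$ is an equivariant subquotient of both $\Gr^w\cF$ and
$\N_k/\N_{k+1}$. It is therefore annihilated by $q^w-q^k$. It follows that
$P_2/P_w$ is annihilated by
$$
\prod_{j=1}^{w-3}(q^j-1).
$$
Since $\ell^{i+1}$ divides $q^j-1$ if and only if $(\ell-1)\ell^i$ divides $j$,
the $\ell$-adic valuation of this product is $e(\ell,w)$. This proves (iii).

Finally, suppose that $c<\ell$, and let $\g$ be the Lazard Lie algebra of
$\T/\gamma_{c+1}\T$. The graded Lie algebra of its lower central series is that
of the group, which by (iii) is $(\q/\q_{>c})\otimes\Z_\ell$. The automorphism
$\phi$ acts on $\Gr^k\g$ by $q^k$. Since $q,q^2,\dots,q^c$ are distinct mod
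$\ell$, the module $\g$ is the direct sum of the eigenspaces
$\g_k=\ker(\phi-q^k)$, $1\le k\le c$, and
$\gamma_k\g=\bigoplus_{j\ge k}\g_j$. The bracket $[\g_i,\g_j]$ lies in
$\g_{i+j}$ when $i+j\le c$, and vanishes otherwise. So $\g$ is isomorphic to
$\Gr\g$. This proves (ii), and completes the proof of Theorem \ref{main}. \qed

\begin{question}
Is $\q\to\Gr T\otimes\Z[1/2]$ injective? When $g\ge 86$, its kernel has no
$\ell$-torsion in degrees $\le\ell+1$, so the first case to consider is that of
3-torsion in degree 5. Does Theorem \ref{h2} hold for all $g\ge 6$?
\end{question}

\end{document}
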